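\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm}
\usepackage[noend]{algorithmic}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\OrderT}{\tilde{\mathrm{O}}}
\newcommand{\Exp}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\ind}{\mathbf{1}}

\title{Maximal Matching in Insertion-deletion Streams\\ in $\Order(\log\log n)$ Passes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A maximal matching of an $n$-vertex graph can be found greedily in one pass over a stream of edge insertions. If edges may also be deleted, then one pass requires space $\Omega(n^2)$. With space $\OrderT(n)$, the best known algorithm makes $\Order(\log n/\log\log n)$ passes and dates back to the introduction of the model in 2012. Assadi et al.\ (SODA 2025) showed that constant-factor approximations to maximum matching take $\Theta(\log\log n)$ passes, but their matchings need not be maximal. An exponential gap therefore remained.

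We close this gap. We give a randomized algorithm that computes a maximal matching in insertion-deletion streams with space $\OrderT(n)$ in $\Order(\log\log n)$ passes, which is optimal. More generally, space $\OrderT(n^{1+1/p})$ suffices for $\Order(\log p)$ passes, for every $p\ge 2$, where $\Order(p)$ passes were known. The algorithm removes vertices with probability proportional to their degrees. We show that this splits any graph into batches that can be matched internally up to a polynomially small remainder, and that these matchings can be found without ever storing a fractional matching of that accuracy.
\end{abstract}

\section{Introduction}
A graph streaming algorithm reads the edges of an $n$-vertex graph one after another, possibly in several passes. It is a \emph{semi-streaming} algorithm if it uses $\OrderT(n)$ bits of memory\footnote{$\OrderT$ hides factors that are poly-logarithmic in $n$. ``With high probability'' means with probability at least $1-\frac1n$.} \cite{fkmsz05}. In \emph{insertion-only} streams edges only arrive, while in \emph{insertion-deletion} (or dynamic) streams they may also be removed again \cite{agm12}. A basic aim of the area is to determine what deletions cost.

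For connectivity they cost only poly-logarithmic factors \cite{agm12}. For other problems they cost much more. Konrad \cite{k19} considered the task of reporting a vertex of large degree together with \emph{witnesses}, that is, many of its neighbours. He showed that in one pass an $\Order(\log n)$-approximation to the largest star takes space $\OrderT(n)$ without deletions and nearly quadratic space with deletions. This gap vanishes with a second pass, since one can first count degrees and then collect witnesses. For matchings, the other main example of such a separation, the gap survives any constant number of passes. We consider the most basic matching problem:

\begin{problem}[\textsf{Maximal Matching}]
Given a graph $G=(V,E)$, output a matching $M\subseteq E$ such that every edge of $G$ has an endpoint that is matched in $M$.
\end{problem}

Without deletions, the greedy algorithm solves this problem in one pass. With deletions, the following is known:
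\begin{itemize}
\item One-pass algorithms require space $\Omega(n^2)$ \cite{dk20}.
\item The filtering method of Lattanzi et al.\ \cite{lmsv11}, as implemented by Ahn et al.\ \cite{agm12}, takes $\Order(p)$ passes with space $\OrderT(n^{1+1/p})$. In semi-streaming space this amounts to $\Order(\log n/\log\log n)$ passes. To our knowledge, this bound has not been improved.
\item Assadi, Behnezhad, Konrad, Naidu and Sundaresan \cite{abkns25} proved that semi-streaming algorithms need $\Omega(\log\log n)$ passes, even to approximate a maximum matching within a constant factor. They also gave an $\Order(\log\log n)$-pass $(1+\epsilon)$-approximation for every fixed $\epsilon>0$.
\end{itemize}
The last algorithm does not give a maximal matching. It guarantees only that the matching number of the unmatched part of the graph drops by a constant factor, so applying it repeatedly does no better than filtering.

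\subsection{Our Results}
We determine the pass complexity of \textsf{Maximal Matching} in insertion-deletion streams up to a constant factor.

For every $k\ge2$, we give an algorithm with space $\OrderT(kn)$ that computes a maximal matching with high probability in
$$\Order\big(1+\log(1+\log_k\Delta)\big)$$
passes, where $\Delta\le n$ is an upper bound on the maximum degree (\textbf{Theorem~\ref{thm:main}}). The graph need not be bipartite, and the stream may contain parallel edges. Each pass computes a linear sketch, and the running time is polynomial.

For $k=2$, this is a semi-streaming algorithm with $\Order(\log\log n)$ passes. By the lower bound of \cite{abkns25}, \textsf{Maximal Matching} thus takes $\Theta(\log\log n)$ passes (\textbf{Corollary~\ref{cor:optimal}}).

For $k=n^{1/p}$, we obtain $\Order(\log p)$ passes with space $\OrderT(n^{1+1/p})$ (\textbf{Corollary~\ref{cor:tradeoff}}). The improvement over filtering is therefore exponential along the entire trade-off between passes and space. We have not tried to optimise constants or logarithmic factors.

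\subsection{Techniques}
Filtering is fast when few vertices remain to be handled. If the maximum degree is $\Delta$ and only the edges incident to some $n/\Delta^{\Omega(1)}$ vertices matter, then each of these vertices can be given space $\Delta^{\Omega(1)}$, and $\Order(1)$ passes suffice. We therefore look for nested sets $V=W_1\supseteq W_2\supseteq\cdots$ such that $G[W_j]$ has maximum degree at most $\Delta_j=\Delta^{(3/4)^{j-1}}$, together with a matching that covers all but $n/\Delta_j^{\Omega(1)}$ vertices of every layer $W_j\setminus W_{j+1}$. The difficulty is that this error is polynomially small, whereas poly-logarithmically many sampled edges per vertex naturally give a relative error of $1/\mathrm{polylog}\,n$.

Our first idea is to remove vertices without matching them yet. Suppose that every vertex $v$ joins a \emph{batch} with probability $\delta d_v$, where $d_v$ is its degree, and give every edge $uv$ the weight $x_{uv}=1/(\delta d_ud_v)$. The expected weight between $v$ and the batch is then
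$$\sum_{u\in\Gamma(v)}\delta d_u\cdot\frac1{\delta d_ud_v}=1\ ,$$
however irregular the graph is. A batch thus carries an almost perfect fractional matching. Removing poly-logarithmically many batches lowers the maximum degree from $\Delta$ to $\Delta^{3/4}$. This takes only two passes, because a vertex can base its decision on witnesses from a small vertex sample whose induced subgraph fits into memory.

Our second idea is to round the fractional matching gradually and without bias. A step matches most vertices and leaves each vertex unmatched with almost exactly a prescribed probability $\eta$. These events are sufficiently independent that $x/\eta$ is again an almost perfect fractional matching on the survivors. The sampling noise determines \emph{which} vertices survive, but it hardly affects the survival probabilities. The survivors inherit the memory of the matched vertices, so the next step can afford a much smaller $\eta$, and $\Order(\log\log\Delta)$ steps reach the desired accuracy. The weights involve reciprocals of degrees, and one witness per vertex lets us estimate these with negligible bias.

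Since the batches are vertex-disjoint and are all fixed before any edge is matched, they can be rounded simultaneously. The pass counts of decomposition, rounding and filtering therefore add up.

\subsection{Further Related Work}
Several of our ingredients have precursors. Running many steps of a process on a vertex sample is the idea behind the $\Order(\log\log n)$-pass maximal independent set algorithm of Ahn et al.\ \cite{acgmw15} and behind round compression \cite{clmmos18,ggkmr18}. The algorithm of \cite{abkns25}, which is the work closest to ours, extracts a constant-factor fractional matching from the former and samples edges from it. Rounding fractional matchings by sampling and edge colouring is familiar from dynamic algorithms \cite{accsw18,w20}. Keeping the unmatched vertices nearly regular is the principle of the R\"odl nibble \cite{r85}, and reusing freed memory for doubly exponential progress appears, for example, in \cite{asswz18}.

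Behnezhad, Hajiaghayi and Harris \cite{bhh19} compute a maximal matching in $\Order(\log\log\Delta)$ rounds of massively parallel computation. They too first reduce to a polynomially small set of exceptional vertices and then treat it by edge sampling. Their machines jointly process $n^{1+\Omega(1)}$ edges of a dense graph in a round, so their algorithm does not fit into semi-streaming space.

One-pass approximations to maximum matching in insertion-deletion streams are fully understood \cite{k15,akly16,dk20,as22}, as is one-pass \textsf{Maximal Matching} with a bounded number of deletions \cite{kkd25}. Without deletions, a maximal matching gives the best approximation factor that one semi-streaming pass can achieve \cite{ajx26}. Maximal independent sets take $\Theta(\log\log n)$ passes with or without deletions \cite{acgmw15,akns24}.

\subsection{Outline}
Section~\ref{sec:prelim} fixes notation and describes how we access the stream. Section~\ref{sec:peel} constructs the batches, and Section~\ref{sec:round} shows how to match a batch almost perfectly. Section~\ref{sec:main} combines these subroutines and proves our results. Two technical lemmas on sampling are proved in the appendix.

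\section{Preliminaries}\label{sec:prelim}
Let $V=[n]$. The stream consists of $\mathrm{poly}(n)$ insertions and deletions of pairs of distinct vertices. Each pair $e$ has a final multiplicity $f_e\ge0$, and the input is the simple graph $G=(V,E)$ with $E=\{e: f_e>0\}$. We write $\Gamma(v)$ for the neighbourhood of $v$ in $G$, $G[A]$ for the subgraph induced by $A$, and $V(M)$ for the set of vertices matched in $M$.

We assume that $n$ exceeds a sufficiently large constant and set
$$\lambda=\lceil100\ln n\rceil\ ,\qquad\text{so that } e^{-\lambda}\le n^{-100}.$$
For a sum $X$ of independent indicator variables with mean $\mu\le\mu'$, and for $0<\epsilon\le1$, we use the Chernoff bounds
$$\Pr[\,|X-\mu|\ge\epsilon\mu\,]\le2e^{-\epsilon^2\mu/3}\qquad\text{and}\qquad\Pr[X\ge(1+\epsilon)\mu']\le e^{-\epsilon^2\mu'/3}\ .$$
We also use Vizing's theorem: a simple graph of maximum degree less than $C$ has a proper edge colouring with $C$ colours, which can be found in polynomial time \cite{mg92}.

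Let $U\subseteq V$, and let $x$ assign non-negative weights to the edges of $G[U]$. The \emph{load} of $v\in U$ and the \emph{imbalance} of $(U,x)$ are
$$\ell_v=\sum_{u\in\Gamma(v)\cap U}x_{uv}\qquad\text{and}\qquad\Phi(U,x)=\sum_{v\in U}|\ell_v-1|\ .$$
The imbalance is zero exactly if $x$ is a perfect fractional matching of $G[U]$.

\subsection*{Sampling Queries}
A \emph{query} consists of a \emph{capacity} $s\ge1$ and a probability $p(e)$ for every pair $e$, where $p(e)$ can be computed from $e$ and the information stored before the pass. To answer it, a set $Y\subseteq E$ is drawn that contains each $e\in E$ independently with probability $p(e)$. The answer is $Y$ if $|Y|\le s$, and \texttt{overflow} otherwise. Different queries use independent randomness.

\begin{lemma}\label{lem:query}
A query of capacity $s$ can be answered in one pass by a linear sketch with $\Order((s+\lambda)\log n)$ bits, including its random bits, up to total variation distance $n^{-20}$.
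\end{lemma}

The proof combines limited independence with sparse recovery and is given in Appendix~\ref{app:query}. A run of our algorithm makes fewer than $n^2$ queries. At the price of adding $n^{-18}$ to its failure probability, we may thus assume that all answers have exactly the distribution above. A run reports \texttt{fail} if it needs an answer that has overflowed. We analyse every subroutine as if capacities were unlimited, and then bound the probability that a needed answer exceeds its capacity. All probabilities can be represented with $\Order(\log n)$ bits at a negligible cost in total variation distance.

\section{Decomposition into Batches}\label{sec:peel}
In this section and the next, $\Delta$ is a real number with $\lambda^{1000}\le\Delta\le n$, and we set
$$q=\Delta^{-1/2},\qquad\tau=\Delta^{2/3},\qquad\gamma=\Delta^{-1/16}\ .$$

\subsection{Degree-proportional Peeling}
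The subroutine \textsc{Peel} removes a sequence of batches from a vertex set $A$. Let $D_1\ge D_2\ge\dots\ge D_I$ be the sequence that contains each of the numbers $\Delta,\Delta/2,\Delta/4,\dots$ that exceeds $\Delta^{3/4}$ exactly $3\lambda^2$ times. There are at most $\frac14\log_2n+1\le\lambda/3$ such numbers, so $I\le\lambda^3$. Observe also that $qD_i\ge1$.

\begin{algorithm}[ht]
\caption{\textsc{Peel}$(A,\Delta)$}\label{alg:peel}
\begin{algorithmic}[1]
\REQUIRE Vertex set $A$ such that $G[A]$ has maximum degree at most $\Delta$
\STATE $A_1\gets A$
\FOR{$i=1,\dots,I$}
\STATE Let $S_i$ contain each vertex of $A$ independently with probability $q$
\FOR{each $v\in A_i$, independently}
\STATE Make each $w\in\Gamma(v)\cap A_i\cap S_i$ a \emph{witness} of $v$, independently with probability $\frac1{qD_i}$
\STATE Put $v$ into $B_i$ with probability $\min\{1,X_v/\lambda\}$, where $X_v$ is the number of these witnesses
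\ENDFOR
\STATE $A_{i+1}\gets A_i\setminus B_i$
\ENDFOR
\RETURN Batches $B_1,\dots,B_I$, for each $v\in B_i$ one witness from iteration $i$, and the set $A_{I+1}$
\end{algorithmic}
\end{algorithm}

When we discuss iteration $i$, we write $d_v=|\Gamma(v)\cap A_i|$. The set $S_i$ is independent of the earlier iterations. Conditioned on these, every $v\in A_i$ therefore satisfies
\begin{equation}\label{eq:bin}
X_v\sim\mathrm{Bin}(d_v,1/D_i)\ ,\qquad\text{and hence}\quad\Pr[X_v>\lambda]\le\frac1{\lambda!}\le e^{-\lambda}\ \text{ if }d_v\le D_i\ .
\end{equation}

\begin{lemma}\label{lem:degree}
With probability at least $1-n^{-50}$, the graph $G[A_i]$ has maximum degree at most $D_i$ for every $i\le I$, and $G[A_{I+1}]$ has maximum degree at most $\Delta^{3/4}$.
\end{lemma}
\begin{proof}
Consider the block of $3\lambda^2$ iterations in which $D_i$ has a given value $D$. Degrees never increase. A vertex $v$ that is present with degree above $D/2$ after the block thus had degree above $D/2$ throughout it. By (\ref{eq:bin}), in each iteration in which this holds, $v$ is removed with conditional probability at least
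$$\Pr[X_v\ge1]/\lambda\ge(1-e^{-1/2})/\lambda\ge1/(3\lambda)\ .$$
So $v$ is present with degree above $D/2$ after the block with probability at most $e^{-\lambda}$. We take a union bound over all vertices and blocks. The claim follows since $D_1=\Delta$ and $D_I/2\le\Delta^{3/4}$.
\end{proof}

\begin{lemma}\label{lem:twopass}
There is a two-pass algorithm with space $\OrderT(n)$ that can be coupled with Algorithm~\ref{alg:peel} so that both have the same output with probability at least $1-2\lambda^{-2}$.
\end{lemma}
\begin{proof}
We draw all sets $S_i$ in advance and let $S=\bigcup_iS_i$. The expected number of edges of $G[S]$ is at most $n\Delta(Iq)^2\le n\lambda^6$. The first pass retrieves $G[S]$ by a query of capacity $n\lambda^8$, which overflows with probability at most $\lambda^{-2}$.

All witnesses lie in $S$. Hence the vertices outside $S$ have no influence on any other vertex, and we can execute all $I$ iterations for the vertices of $S$ in memory. This determines the sets $A_i\cap S_i$.

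In the second pass, for every $v\in A\setminus S$ and every $i$, a query of capacity $\lambda$ samples the edges between $v$ and $A_i\cap S_i$ with probability $1/(qD_i)$. For each such $v$, we then use the answers for $i=1,2,\dots$ as its witness sets until $v$ joins a batch, and we ignore the later answers. This reproduces Algorithm~\ref{alg:peel}, unless some $v\in A_i$ has $X_v>\lambda$ in iteration $i$. By Lemma~\ref{lem:degree} and (\ref{eq:bin}), this has probability at most $n^{-50}+nIe^{-\lambda}\le\lambda^{-2}$.
\end{proof}

\subsection{Batches Have Small Imbalance}
We now show that a batch carries an almost perfect fractional matching once its few vertices of small degree are set aside.

\begin{lemma}\label{lem:balance}
Condition on the iterations before iteration $i$, and suppose that $G[A_i]$ has maximum degree at most $D_i$. Fix a set $K$ with
$$\{v\in A_i:d_v\ge4\tau\}\subseteq K\subseteq\{v\in A_i:d_v\ge\tau\}\ ,$$
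and give every edge $uv$ of $G[K]$ the weight $x_{uv}=\frac{\lambda D_i}{d_ud_v}$. Then all weights are at most $\lambda\Delta^{-1/3}$, and
$$\Exp|B_i\setminus K|\le\gamma n\ ,\qquad\Exp\,\Phi(B_i\cap K,x)\le\gamma n\ .$$
\end{lemma}
\begin{proof}
The bound on the weights follows from $D_i\le\Delta$ and $\tau^2=\Delta^{4/3}$. Let $\delta=1/(\lambda D_i)$, so that
\begin{equation}\label{eq:identity}
\delta d_u\cdot x_{uv}=1/d_v\ .
\end{equation}
By (\ref{eq:bin}), we have $\Pr[u\in B_i]\le\Exp X_u/\lambda=\delta d_u$ for all $u\in A_i$. Using $D_i\ge\Delta^{3/4}$, we get
\begin{equation}\label{eq:light}
\Exp|B_i\setminus K|\le\delta\sum_{u\in A_i\setminus K}d_u\le4\delta\tau n\le n\Delta^{-1/12}\le\gamma n\ .
\end{equation}

Conditioned on $S_i$, the events $u\in B_i$ are independent. Let $\pi_u=\Pr[u\in B_i\mid S_i]$. We first show that $\pi_u$ is close to $\delta d_u$ for $u\in K$. Let $s_u=|\Gamma(u)\cap A_i\cap S_i|\sim\mathrm{Bin}(d_u,q)$. Then $\Exp[X_u/\lambda\mid S_i]=\delta s_u/q$, and
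$$\Exp|s_u/q-d_u|\le\sqrt{d_u/q}\le d_u/\sqrt{q\tau}=d_u\Delta^{-1/12}\ .$$
The difference $\delta s_u/q-\pi_u$ is non-negative and stems only from the event $X_u>\lambda$. By (\ref{eq:bin}), its expectation is at most $ne^{-\lambda}\le\delta d_u\Delta^{-1/12}$. Hence
\begin{equation}\label{eq:pi}
\Exp|\pi_u-\delta d_u|\le2\delta d_u\Delta^{-1/12}\ .
\end{equation}

For every $v\in K$, let $\ell_v=\sum_{u\in\Gamma(v)\cap K}\ind[u\in B_i]\,x_{uv}$. This is the load of $v$ whenever $v\in B_i$. By (\ref{eq:identity}),
$$\ell_v-1=\sum_{u\in\Gamma(v)\cap K}(\ind[u\in B_i]-\pi_u)x_{uv}+\sum_{u\in\Gamma(v)\cap K}(\pi_u-\delta d_u)x_{uv}-\frac{|\Gamma(v)\cap(A_i\setminus K)|}{d_v}\ .$$
By conditional independence and (\ref{eq:identity}), the second moment of the first term is at most $\sum_u\delta d_ux_{uv}^2\le\lambda\Delta^{-1/3}$. Its expected absolute value is thus at most $\Delta^{-1/12}$. By (\ref{eq:identity}) and (\ref{eq:pi}), the expected absolute value of the second term is at most $2\Delta^{-1/12}$.

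The third term is deterministic. It enters the imbalance only if $v\in B_i$, which has probability at most $\delta d_v$. By (\ref{eq:light}), its total expected contribution is at most
$$\delta\sum_{v\in K}|\Gamma(v)\cap(A_i\setminus K)|\le\delta\sum_{u\in A_i\setminus K}d_u\le n\Delta^{-1/12}\ .$$
Altogether, $\Exp\,\Phi(B_i\cap K,x)\le4n\Delta^{-1/12}\le\gamma n$.
\end{proof}

\section{Rounding with Polynomially Small Loss}\label{sec:round}
In this section, we turn the weights of Lemma~\ref{lem:balance} into a matching. We first explain how the algorithm accesses these weights. We then analyse a single rounding step, and finally iterate it.

\subsection{Estimating Reciprocal Degrees with a Witness}
In the presence of parallel edges, counters do not reveal the degrees $d_v$. We cannot afford estimates with polynomially small relative error either. It turns out that coarse estimates of $1/d_v$ suffice, provided that they are unbiased.

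\begin{lemma}\label{lem:estimate}
Let $A\subseteq V$ be a stored set, let $v\in A$, and let $d=|\Gamma(v)\cap A|$.
\begin{enumerate}
\item[(a)] One pass and additional space $\OrderT(1)$ yield a number $\tilde d$ that lies in $[d/2,2d]$ with probability at least $1-n^{-50}$.
\item[(b)] Let $1/n\le\epsilon\le1/2$. Given a number $\tilde d\in[d/2,2d]$ and a witness $w\in\Gamma(v)\cap A$, one pass and additional space $\OrderT(\epsilon^{-2})$ yield a number $Z$ that can be coupled with a random variable $\zeta$ so that
$$\Exp\,\zeta=1\ ,\qquad|\zeta-1|\le\epsilon\ \text{ always}\ ,\qquad\Pr[Z\ne\zeta/d]\le n^{-50}\ .$$
\end{enumerate}
\end{lemma}

The proof is given in Appendix~\ref{app:estimate}. Our weights always have the form $x_{uv}=c/(d_ud_v)$ for a known number $c$. After applying part (b) independently to all vertices concerned, the algorithm can thus evaluate $x_{uv}\zeta_u\zeta_v=cZ_uZ_v$ for every pair $uv$, unless one of the couplings fails.

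\subsection{A Single Rounding Step}
Let $T=\lceil\gamma^{-2}\rceil$. The subroutine \textsc{Round-Step} aims to leave every vertex unmatched with probability $\eta$. Choosing a random colour class of a sampled graph gives the right probabilities. Doing so separately in $T$ random parts gives the independence we need.

\begin{algorithm}[ht]
\caption{\textsc{Round-Step}$(U,x,\eta)$}\label{alg:step}
\begin{algorithmic}[1]
\REQUIRE $\gamma^{1/4}\le\eta\le\frac1{64}$, and $Tx_e\le\gamma^2$ for every edge $e$ of $G[U]$
\STATE $C\gets\lceil20\lambda/\eta^2\rceil$
\STATE \emph{First pass:} Draw fresh independent $\zeta_v\in[1-\frac\eta{10},1+\frac\eta{10}]$ with mean $1$, for $v\in U$ (Lemma~\ref{lem:estimate}(b))
\STATE Assign every $v\in U$ independently to a uniform random part $h(v)\in[T]$
\STATE \emph{Second pass:} Let $H$ contain each edge $uv$ of $G[U]$ with $h(u)=h(v)$ independently with probability $(1-\eta)\,C\,T\,x_{uv}\zeta_u\zeta_v$
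\STATE Obtain $H'$ from $H$ by deleting all edges with an endpoint of degree at least $C$ in $H$
\FOR{each part, independently}
\STATE Properly colour the edges of $H'$ in this part with colours from $[C]$, by a fixed rule
\STATE Choose a uniform random colour in $[C]$ and select the edges of this colour in the part
\ENDFOR
\RETURN The matching formed by the selected edges, and the set $U'\subseteq U$ it leaves unmatched
\end{algorithmic}
\end{algorithm}

The sampling probabilities are valid, since they are at most $C\gamma^2\le21\lambda\gamma^{3/2}\le1$.

\begin{lemma}\label{lem:step}
Let $\Psi=\Phi(U,x)+\gamma n$ and $\Psi'=\Phi(U',x/\eta)+\gamma n$. Then
$$\Exp|H|\le C(|U|+\Psi)\ ,\qquad\Exp|U'|\le\eta|U|+\frac{46}\eta\Psi\ ,\qquad\Exp\,\Psi'\le\eta^{-3}\Psi\ .$$
\end{lemma}
\begin{proof}
Let $\ell_v$ be the loads of $(U,x)$, and let $\Phi=\Phi(U,x)$. In this proof, sums over $v$ range over $U$, and sums over $u$ range over $\Gamma(v)\cap U$.

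\emph{Loads within the parts.} Let $y_v=T\sum_u\ind[h(u)=h(v)]\,x_{uv}$. The indicators are independent, so $y_v$ has mean $\ell_v$ and variance at most $T\sum_ux_{uv}^2\le\gamma^2\ell_v$. Since $\sqrt{\ell_v}\le1+|\ell_v-1|$, we obtain
\begin{equation}\label{eq:y}
\Exp\sum_v|y_v-1|\le\sum_v\Big(|\ell_v-1|+\gamma\sqrt{\ell_v}\Big)\le2\Phi+\gamma n\ .
\end{equation}
Let $g_v$ and $g'_v$ be the degrees of $v$ in $H$ and $H'$. The variables $\zeta_v$ are independent and have mean $1$, so
\begin{equation}\label{eq:g}
\Exp[g_v\mid h]=(1-\eta)Cy_v\ .
\end{equation}
In particular, $\Exp|H|\le C\sum_v\ell_v\le C(|U|+\Phi)$, which gives the first claim.

\emph{Survival probabilities.} Fix $h$. The number of deleted edges is at most $\sum_vg_v\ind[g_v\ge C]$. We bound the expectation of each summand by distinguishing two cases.

Suppose first that $y_v\le1+\eta/10$. Conditioned on all the $\zeta$-values, $g_v$ is a sum of independent indicators with mean at most $(1-\eta)(1+\eta/10)^3C\le(1-\eta/2)C$. The Chernoff bound with $\epsilon=\eta/2$ gives
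$$\Pr[g_v\ge C\mid h]\le\exp\big(-\eta^2(1-\eta/2)C/12\big)\le e^{-\lambda}\ ,$$
so the summand has expectation at most $ne^{-\lambda}$. Suppose next that $y_v>1+\eta/10$. Then $y_v\le\frac{11}\eta|y_v-1|$, and by (\ref{eq:g}) the summand has expectation at most $\frac{11C}\eta|y_v-1|$.

Given $H$, the vertex $v$ is matched with probability exactly $g'_v/C$. By (\ref{eq:g}), the probability $\pi_v=\Pr[v\in U'\mid h]$ thus satisfies
$$\pi_v-\eta=(1-\eta)(1-y_v)+\frac1C\,\Exp[g_v-g'_v\mid h]\ .$$
Let $\Pi=\sum_v|\pi_v-\eta|$. Every deleted edge has two endpoints, so
$$\Pi\le\Big(1+\frac{22}\eta\Big)\sum_v|y_v-1|+2n^2e^{-\lambda}\ .$$
Taking the expectation over $h$ and using (\ref{eq:y}), we get
\begin{equation}\label{eq:Pi}
\Exp\,\Pi\le\frac{23}\eta(2\Phi+\gamma n)+2n^2e^{-\lambda}\le\frac{46}\eta\Psi\ .
\end{equation}
The second claim follows, because $\Exp[\,|U'|\mid h]=\sum_v\pi_v\le\eta|U|+\Pi$.

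\emph{The new loads.} For every $v\in U$, let $\ell'_v=\frac1\eta\sum_u\ind[u\in U']\,x_{uv}$. Then $\Phi(U',x/\eta)\le\sum_v|\ell'_v-1|$, and
\begin{equation}\label{eq:newload}
\ell'_v-1=(\ell_v-1)+\frac1\eta\sum_u(\pi_u-\eta)x_{uv}+\frac{Q_v}\eta\ ,\quad\text{where }Q_v=\sum_u(\ind[u\in U']-\pi_u)x_{uv}\ .
\end{equation}
For the middle term, we exchange the order of summation and use $|\pi_v-\eta|\le1$:
\begin{equation}\label{eq:middle}
\sum_v\sum_u|\pi_u-\eta|\,x_{uv}=\sum_v\ell_v|\pi_v-\eta|\le\Pi+\Phi\ .
\end{equation}
Conditioned on $h$, the variable $Q_v$ has mean zero. Moreover, the outcomes in different parts are independent, since each depends only on the $\zeta$-values, the sampled edges and the chosen colour of that part. Therefore
$$\Exp\,Q_v^2\le\Exp\sum_{j\in[T]}\Big(\sum_u\ind[h(u)=j]\,x_{uv}\Big)^2\le\frac{\ell_v^2}T+\sum_ux_{uv}^2\le\gamma^2(\ell_v+1)^2\ .$$
It follows that $\sum_v\Exp|Q_v|\le\gamma(2n+\Phi)\le2\Psi$. Combining this with (\ref{eq:Pi}), (\ref{eq:newload}) and (\ref{eq:middle}) yields
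$$\Exp\,\Psi'\le\Psi+\frac1\eta\Big(\frac{46}\eta\Psi+\Psi\Big)+\frac2\eta\Psi\le\frac{50}{\eta^2}\Psi\le\eta^{-3}\Psi\ .$$
\end{proof}

\subsection{Rounding a Batch}
A step needs space $\OrderT(\eta^{-2})$ per vertex. When about $\sigma n$ vertices are left, space $\OrderT(kn)$ thus allows us to take $\eta=\sqrt{\sigma/k}$. The imbalance may grow from step to step, but it starts so small that we can continue until $\sigma$ is close to
$$\sigma^*=\gamma^{1/4}=\Delta^{-1/64}\ .$$

\begin{algorithm}[ht]
\caption{\textsc{Round-Batch}$(B_i,k)$}\label{alg:batch}
\begin{algorithmic}[1]
\REQUIRE Batch $B_i$ of \textsc{Peel}$(A,\Delta)$ with its witnesses, the set $A_i$, and $k\ge\lambda$
\STATE In one pass, compute an estimate $\tilde d_v$ of $d_v=|\Gamma(v)\cap A_i|$ for every $v\in B_i$ (Lemma~\ref{lem:estimate}(a))
\STATE $U_0\gets\{v\in B_i:\tilde d_v\ge2\tau\}$, \ $\sigma_0\gets1$, \ $t\gets0$; \ let $x_{uv}$ denote $\lambda D_i/(d_ud_v)$
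\WHILE{$\sigma_t>64\sigma^*$}
\STATE \textbf{if} $|U_t|>\lambda^6\sigma_tn$ \textbf{then} report \texttt{fail}
\STATE $\eta_t\gets\max\{\sqrt{\sigma_t/k},\ \sigma^*/\sigma_t\}$
\STATE $(M_t,U_{t+1})\gets\textsc{Round-Step}(U_t,\,x/\sigma_t,\,\eta_t)$, with capacity $\lambda^7kn$ for the graph $H$
\STATE $\sigma_{t+1}\gets\eta_t\sigma_t$, \ $t\gets t+1$
\ENDWHILE
\RETURN The union of the matchings $M_t$
\end{algorithmic}
\end{algorithm}

\begin{lemma}\label{lem:batch}
Algorithm~\ref{alg:batch} uses $\Order(1+\log(1+\log_k\Delta))$ passes and space $\OrderT(kn)$. Condition on the iterations of \textsc{Peel} before iteration $i$, and suppose that $G[A_i]$ has maximum degree at most $D_i$. Then, with probability at least $1-\lambda^{-5}$ over iteration $i$ and its own random choices, the algorithm returns a matching of $G[B_i]$ that leaves at most $n\Delta^{-1/128}$ vertices of $B_i$ unmatched.
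\end{lemma}
\begin{proof}
The numbers $\sigma_t$ and $\eta_t$ are deterministic, and $\sigma_t\ge\sigma^*$ for all $t$. If $\eta_t=\sigma^*/\sigma_t$, then step $t$ is the last one. In all other steps, $\sigma_{t+1}/k=(\sigma_t/k)^{3/2}$. Every executed step $t$ therefore satisfies
$$k^{-(3/2)^t}=\sigma_t/k\ge\sigma^*/k\ ,\qquad\text{which implies}\quad(3/2)^t\le1+\log_k\Delta\ .$$
Each step takes two passes, which proves the bound on the passes. In particular, there are $\Order(\log\lambda)$ steps. Since $\eta_t^{-2}\le k/\sigma_t$, the estimates in step $t$ take space $|U_t|\cdot\OrderT(k/\sigma_t)$. This is $\OrderT(kn)$ by the test on $|U_t|$, and the query for $H$ takes space $\OrderT(kn)$ as well.

We turn to correctness. For the analysis, imagine that the estimates $\tilde d_v$ are drawn for all $v\in A_i$ before iteration $i$. This is legitimate because they depend only on $A_i$ and on fresh randomness. With probability at least $1-n^{-49}$, all of them are correct within a factor of $2$, and we condition on such values. Then $K=\{v\in A_i:\tilde d_v\ge2\tau\}$ is a fixed set as in Lemma~\ref{lem:balance}, and $U_0=B_i\cap K$.

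The requirements of \textsc{Round-Step} hold in every step. Indeed, $\sigma^*\le\eta_t\le1/64$ by the loop condition and since $k\ge\lambda\ge64^2$. By Lemma~\ref{lem:balance},
$$T\cdot\frac{x_e}{\sigma_t}\le2\gamma^{-2}\cdot\lambda\Delta^{-1/3}\cdot\gamma^{-1/4}=\gamma^2\cdot2\lambda\Delta^{-13/192}\le\gamma^2\ .$$
Every $v\in B_i$ has a witness in $\Gamma(v)\cap A_i$, so Lemma~\ref{lem:estimate}(b) applies. Its couplings all succeed with probability at least $1-n^{-48}$.

Consider the process that uses the variables $\zeta_v$, has unlimited capacities and omits the test on $|U_t|$. Let $\Psi_t=\Phi(U_t,x/\sigma_t)+\gamma n$. Lemma~\ref{lem:balance} gives $\Exp\,\Psi_0\le2\gamma n$. Using Lemma~\ref{lem:step} and $\eta_t+46/\eta_t\le\eta_t^{-3}$, we obtain by induction that
$$\Exp\,\Psi_t\le2\gamma n\,\sigma_t^{-3}\qquad\text{and}\qquad\Exp|U_t|\le\sigma_tn+2\gamma n\,\sigma_t^{-3}\ .$$
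As $\gamma=(\sigma^*)^4\le\sigma_t^4$, this implies
$$\Exp\,\Psi_t\le2\sigma_tn\qquad\text{and}\qquad\Exp|U_t|\le3\sigma_tn\ .$$
By Lemma~\ref{lem:step}, the expected size of $H$ in step $t$ is thus at most $21\lambda\eta_t^{-2}\cdot5\sigma_tn\le105\lambda kn$. By Markov's inequality, step $t$ violates the test on $|U_t|$ or the capacity of $H$ with probability at most $108\lambda^{-6}$.

When the loop ends, we have $\sigma_t\le64\sigma^*$, and the unmatched vertices of $B_i$ are those in $U_t\cup(B_i\setminus K)$. Their expected number is at most $192\sigma^*n+\gamma n\le193\,n\Delta^{-1/64}$. It exceeds $n\Delta^{-1/128}$ with probability at most $193\Delta^{-1/128}\le193\lambda^{-7}$. All failure probabilities together are $\Order(\lambda^{-6}\log\lambda)\le\lambda^{-5}$.
\end{proof}

\section{Algorithm for \textsf{Maximal Matching}}\label{sec:main}
It remains to deal with the few vertices that the rounding leaves unmatched. We describe a subroutine for this task and then give the complete algorithm.

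\subsection{Filtering around a Small Set}
The next lemma is the filtering argument of Lattanzi et al.\ \cite{lmsv11}, restricted to the edges incident to a given set.

\begin{lemma}\label{lem:filter}
Let $R\subseteq W\subseteq V$ be stored sets and let $b\ge2$. There is an algorithm \textsc{Filter}$(W,R,b)$ with $1000$ passes and space $\OrderT(n+|R|b)$ that has the following property. If $G[W]$ has maximum degree at most $b^{1000}$, then with probability at least $1-n^{-50}$ it finds a matching of $G[W]$ that matches an endpoint of every edge of $G[W]$ incident to $R$.
\end{lemma}
\begin{proof}
Let $r=|R|$, where we may assume that $r\ge1$, and let $m_t=rb^{1000-t}$. For $t=0,\dots,999$, let $F_t$ be the set of edges of $G[W]$ that are incident to $R$ and whose endpoints are both unmatched before pass $t$. In pass $t$, we sample each edge of $F_t$ with probability $p_t=\min\{1,\lambda rb/m_t\}$, using capacity $2\lambda rb$. We then extend the matching greedily by sampled edges.

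We have $|F_0|\le m_0$. Suppose that $|F_t|\le m_t$. Then the query overflows with probability at most $e^{-\lambda rb/3}\le n^{-66}$. If $p_t=1$, then no edge of $F_t$ remains afterwards. Otherwise, let $N$ be the set of vertices matched in this pass. Each new matching edge is incident to $R$, so $|N|\le2r$. The set $F_{t+1}$ consists of the edges of $F_t$ that avoid $N$, and none of these was sampled. For a fixed set $N$ that is avoided by more than $m_{t+1}$ edges of $F_t$, this happens with probability at most $e^{-p_tm_{t+1}}=e^{-\lambda r}$. Hence
$$\Pr[\,|F_{t+1}|>m_{t+1}]\le(n+1)^{2r}e^{-\lambda r}\le n^{-97}\ .$$
Since $p_{999}=1$, the lemma follows by a union bound over the passes.
\end{proof}

\subsection{Main Algorithm}
The main algorithm first computes all batches, then rounds them in parallel, and finally filters the layers in order of decreasing degree bounds.

\begin{algorithm}[ht]
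\caption{Insertion-deletion Streaming Algorithm for \textsf{Maximal Matching}}\label{alg:main}
\begin{algorithmic}[1]
\REQUIRE Upper bound $\Delta\le n$ on the maximum degree, parameter $k\ge\lambda$
\STATE $W_1\gets V$, \ $\Delta_1\gets\Delta$, \ $L\gets0$
\WHILE{$\Delta_{L+1}>k^{1000}$}
\STATE $L\gets L+1$
\STATE Run \textsc{Peel}$(W_L,\Delta_L)$, and let $W_{L+1}$ be the set of remaining vertices
\STATE $\Delta_{L+1}\gets\Delta_L^{3/4}$
\ENDWHILE
\STATE Run \textsc{Round-Batch} on all batches in parallel, and let $M$ be the union of the matchings
\FOR{$j=1,\dots,L+1$}
\STATE \textbf{if} $j\le L$ \textbf{then} $R_j\gets(W_j\setminus W_{j+1})\setminus V(M)$ and $b_j\gets\Delta_j^{1/1000}$
\STATE \textbf{if} $j=L+1$ \textbf{then} $R_j\gets W_j\setminus V(M)$ and $b_j\gets k$
\STATE \textbf{if} $|R_j|\,b_j>kn$ \textbf{then} report \texttt{fail}
\STATE $M\gets M\cup\textsc{Filter}(W_j\setminus V(M),R_j,b_j)$
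\ENDFOR
\RETURN $M$
\end{algorithmic}
\end{algorithm}

\begin{theorem}\label{thm:main}
For every $k\ge2$, there is a randomized insertion-deletion streaming algorithm that, given an upper bound $1\le\Delta\le n$ on the maximum degree, uses space $\OrderT(kn)$ and
$$\Order\big(1+\log(1+\log_k\Delta)\big)$$
passes. It outputs a maximal matching with probability at least $1-n^{-10}$, and otherwise reports \texttt{fail}.
\end{theorem}
\begin{proof}
Replacing $k$ by $\max\{k,\lambda\}$ costs only a logarithmic factor in space, so we assume that $k\ge\lambda$. We first analyse one run of Algorithm~\ref{alg:main}. For $j\le L$ we have $\lambda^{1000}\le\Delta_j\le n$, so Sections~\ref{sec:peel} and~\ref{sec:round} apply with $\Delta_j$ in the place of $\Delta$.

\emph{Passes and space.} Since $\log_k\Delta_j=(3/4)^{j-1}\log_k\Delta$, we have $L=\Order(1+\log(1+\log_k\Delta))$, and in particular $L\le\lambda$. Peeling takes $2L$ passes and filtering takes $1000(L+1)$ passes. The calls to \textsc{Round-Batch} share their passes, whose number is bounded in Lemma~\ref{lem:batch}. For every vertex, we store its batch and its witness. This determines all sets $W_j$ and $A_i$. There are at most $L\lambda^3\le\lambda^4$ batches, and every subroutine uses space $\OrderT(kn)$. The total space is thus $\OrderT(kn)$.

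\emph{Correctness.} By Lemmas~\ref{lem:degree} and~\ref{lem:twopass}, except with probability $3L\lambda^{-2}$, every call to \textsc{Peel} is simulated correctly and obeys its degree bounds. In that case, $G[W_j]$ has maximum degree at most $\Delta_j\le b_j^{1000}$ for every $j\le L+1$.

By Lemma~\ref{lem:batch}, the probability that a given batch obeys its degree bound and yet is not rounded successfully is at most $\lambda^{-5}$. Except with a further probability of $1/\lambda$, we thus have for every $j\le L$ that
$$|R_j|\le\lambda^3n\Delta_j^{-1/128}\le n\Delta_j^{3/1000-1/128}\le n/b_j\ .$$
Clearly $|R_{L+1}|\,b_{L+1}\le kn$, so the tests on $|R_j|$ are passed. By Lemma~\ref{lem:filter}, all calls to \textsc{Filter} then succeed except with probability $(L+1)n^{-50}$.

Suppose that none of these failures occurs. The batches are disjoint and \textsc{Filter} only uses unmatched vertices, so $M$ is a matching. Assume that both endpoints of an edge $uv$ are unmatched at the end. Let $j$ be the largest index such that $u,v\in W_j$. Then $u$ or $v$ lies in $R_j$, and $uv$ is an edge of the graph on which the $j$th call to \textsc{Filter} operates. This call matches $u$ or $v$, a contradiction. One run therefore returns a maximal matching with probability $1-\Order(1/\lambda)\ge1/2$.

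\emph{Amplification.} We execute $\lceil10\log_2n\rceil$ independent runs in parallel and check their outputs in one more pass. For each returned matching $M$, we count the multiplicity of every pair in $M$, as well as the total multiplicity of all pairs that avoid $V(M)$. Multiplicities are non-negative, so $M$ is a maximal matching of $G$ exactly if the former counts are positive and the latter is zero. We output any matching that passes this check, and report \texttt{fail} if there is none.
\end{proof}

\subsection{Optimality and Extensions}
The lower bound that complements our algorithm is due to Assadi et al.

\begin{theorem}[{\cite[Result 2]{abkns25}}]\label{thm:lb}
Every randomized semi-streaming algorithm that, with constant probability, computes an $\Order(1)$-approximate maximum matching in insertion-deletion streams makes $\Omega(\log\log n)$ passes, even on bipartite graphs.
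\end{theorem}

A maximal matching has at least half the size of a maximum matching. Theorem~\ref{thm:main} with $k=2$ and $\Delta=n$, together with Theorem~\ref{thm:lb}, therefore gives:

\begin{corollary}\label{cor:optimal}
In insertion-deletion streams, $\Theta(\log\log n)$ passes are necessary and sufficient for randomized semi-streaming algorithms for \textsf{Maximal Matching}.
\end{corollary}

The endpoints of a maximal matching form a vertex cover of at most twice the minimum size. Choosing $k=\max\{2,n^{1/p}\}$ and $\Delta=n$, we obtain:

\begin{corollary}\label{cor:tradeoff}
For every $p\ge2$, a maximal matching and a $2$-approximate minimum vertex cover can be computed with high probability in insertion-deletion streams with space $\OrderT(n^{1+1/p})$ in $\Order(\log p)$ passes.
\end{corollary}

A vertex cover that is $2$-approximate in expectation was already known to be computable in $\Order(\log\log n)$ semi-streaming passes, by combining \cite{acgmw15} and \cite{v24} (see \cite{abkns25}). Ours comes with a matching that certifies the factor of $2$.

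\appendix

\section{Sampling Lemma}\label{app:query}
\begin{proof}[Proof of Lemma~\ref{lem:query}]
We may assume that $s$ is an integer with $s\le n^2$. Let $P\le\mathrm{poly}(n)$ be a prime that exceeds both $n^{50}$ and the length of the stream, and identify the vertex pairs with distinct numbers in $[n^2]$. We round every $p(e)$ down to a multiple of $1/P$. This changes the distribution of the answer by at most $n^2/P$.

\emph{Sampling.} Let $s'=s+\lambda$ and $\kappa=50s'$. Let $h$ be a uniform random polynomial over $\mathbb F_P$ of degree less than $\kappa$. Its values are uniform in $\{0,\dots,P-1\}$ and $\kappa$-wise independent. Set $Y=\{e\in E:h(e)<p(e)P\}$, and let $Y^*$ be a fully independent sample with the same probabilities.

Consider a set $E'\subseteq E$ with $\mu:=\sum_{e\in E'}p(e)\le4s'$. We claim that $Y\cap E'$ and $Y^*\cap E'$ have total variation distance at most $2^{-\kappa}$. Every $B\subseteq E'$ with $|B|\le\kappa$ is contained in either sample with probability $p(B):=\prod_{e\in B}p(e)$. Let $A\subseteq E'$ with $|A|<\kappa$. By the Bonferroni inequalities, $\Pr[Y\cap E'=A]$ and $\Pr[Y^*\cap E'=A]$ both lie between the two values of
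$$\sum_{A\subseteq B\subseteq E',\ |B|\le j}(-1)^{|B\setminus A|}p(B)\qquad\text{for }j=\kappa-1\text{ and }j=\kappa\ .$$
They thus differ by at most $\sum_{B\supseteq A,\,|B|=\kappa}p(B)$. Moreover, $\sum_{|B|=\kappa}p(B)\le\mu^\kappa/\kappa!$, and this also bounds the probability that either sample has $\kappa$ or more elements in $E'$. Summing over $A$, the total variation distance is at most $2^\kappa\mu^\kappa/\kappa!\le(2e\mu/\kappa)^\kappa\le2^{-\kappa}$, as claimed.

If $\sum_{e\in E}p(e)\le4s'$, we apply the claim to $E'=E$. Otherwise, we choose $E'$ with $3s'\le\mu\le4s'$. The Chernoff bound gives $\Pr[\,|Y^*\cap E'|\le s]\le2e^{-4s'/9}\le2n^{-44}$. By the claim, each of $Y$ and $Y^*$ then overflows except with probability $3n^{-44}$.

\emph{Recovery.} Let $g_e=f_e\cdot\ind[h(e)<p(e)P]\in\mathbb F_P$. The support of $g$ is $Y$. During the pass, we maintain the sums $\sum_eg_e\,e^j$ for $0\le j<2s$, and the fingerprint $\sum_eg_ez^e$ for a uniform random $z\in\mathbb F_P$. Vandermonde matrices are invertible, so at most one vector with at most $s$ non-zero entries has these $2s$ sums. Syndrome decoding of Reed--Solomon codes finds it in polynomial time if it exists. If it exists and has the correct fingerprint, we return its support, and otherwise we return \texttt{overflow}. A vector different from $g$ passes this test with probability at most $n^2/P$.

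We store $\Order(s')$ field elements, and all errors together are below $n^{-20}$.
\end{proof}

\section{Missing Proof: Degree Estimates}\label{app:estimate}
\begin{proof}[Proof of Lemma~\ref{lem:estimate}]
(a) For $j=0,\dots,\lceil\log_2n\rceil$, we sample the edges between $v$ and $A$ with probability $2^{-j}$ and capacity $60\lambda$. We return $2^j$ times the size of the sample, for the smallest $j$ that does not overflow. Let $j^*$ be the smallest $j$ with $d2^{-j}\le30\lambda$. Query $j^*$ overflows with probability at most $e^{-10\lambda}$. The estimate for $j=0$ is exact. For $1\le j\le j^*$, the expected sample size exceeds $15\lambda$, so the estimate lies in $[d/2,3d/2]$ except with probability $2e^{-15\lambda/12}$. A union bound proves (a).

(b) Let $m=100\lambda/\epsilon^2$ and $\rho=\min\{1,m/\tilde d\}$. We sample the edges between $v$ and $A\setminus\{w\}$ with probability $\rho$ and capacity $4m$. The size of the sample is $X\sim\mathrm{Bin}(d-1,\rho)$, and we return $Z=\rho/(X+1)$.

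If $\rho=1$, then $d\le2m$ and $Z=1/d$, so we take $\zeta=1$. Otherwise, $\mu:=\rho d\in[m/2,2m]$. Using $\frac d{j+1}\binom{d-1}j=\binom d{j+1}$, we obtain
$$\Exp[dZ]=\sum_{j=0}^{d-1}\binom d{j+1}\rho^{j+1}(1-\rho)^{d-1-j}=1-(1-\rho)^d\in[1-e^{-\lambda},1]\ .$$
We have $\mu-1\le\Exp X\le\mu$. By the Chernoff bound, except with probability $2e^{-\epsilon^2(\mu-1)/27}\le e^{-\lambda}$,
$$|X+1-\mu|\le\epsilon\mu/3+1\le\epsilon\mu/2\ .$$
On this event, the query does not overflow and $dZ=\mu/(X+1)\in[1-\epsilon,1+\epsilon]$.

Let $\zeta'=dZ$ on this event and $\zeta'=1$ otherwise. Since $0<dZ\le n$, the bias $\beta=\Exp\,\zeta'-1$ satisfies $|\beta|\le2ne^{-\lambda}$. Independently, with probability $|\beta|/(\epsilon+|\beta|)$ let $\zeta=1-\epsilon\cdot\mathrm{sign}(\beta)$, and otherwise let $\zeta=\zeta'$. Then $\Exp\,\zeta=1$ and $|\zeta-1|\le\epsilon$. Finally,
$$\Pr[\zeta\ne dZ]\le e^{-\lambda}+2n^2e^{-\lambda}\le n^{-50}\ .$$
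\end{proof}

\end{document}
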